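\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\osc}{\operatorname{osc}}

\title[Rigid Gromov--Thurston manifolds]{Quasi-isometrically rigid Gromov--Thurston manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed hyperbolic $4$-manifolds $N$ containing totally geodesic surfaces $V$ such that, for all large $k$, the $k$-fold cyclic cover $M_k$ of $N$ branched along $V$, with its negatively curved Gromov--Thurston metric, has these properties:
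\begin{itemize}
\item every quasi-isometry of the universal cover of $M_k$ is at bounded distance from an isometry;
\item $\pi_1(M_k)$ has finite index in its quasi-isometry group;
\item two such manifolds have quasi-isometric fundamental groups only if they have a common finite cover, and $k$ is a quasi-isometry invariant.
\end{itemize}
Pansu proved the first property for quaternionic and Cayley hyperbolic manifolds. Our examples are not locally symmetric and have the lowest possible dimension. We deduce that closed $4$-manifolds with curvature in $[-1,0)$ and volume at most $v$ represent $v^{\Theta(v)}$ quasi-isometry classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the following strong form of Mostow rigidity.

\begin{defn}
A closed Riemannian manifold $M$ is \emph{quasi-isometrically rigid} if every quasi-isometry of its universal cover is at bounded distance from an isometry.
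\end{defn}

In dimensions $2$ and $3$ no negatively curved manifold is rigid, because its universal cover is quasi-isometric to real hyperbolic space. Real and complex hyperbolic manifolds are not rigid in any dimension. Pansu \cite{Pa} proved that quaternionic and Cayley hyperbolic manifolds, of dimension at least $8$, are rigid. Similar theorems hold for Fuchsian buildings \cite{BP,Xie}, for hyperbolic manifolds with geodesic boundary \cite{Fr,BKM}, and for certain singular spaces and amalgams \cite{KK,La,BK}. To our knowledge, Pansu's manifolds were the only closed negatively curved manifolds known to be rigid.

The basic examples that are not locally symmetric are the branched covers of Gromov and Thurston \cite{GT}. Sisto and Viaggi \cite{SV} recently gave criteria that distinguish their homotopy types, and pointed out how little is understood about their classification up to commensurability or quasi-isometry. Building on \cite{CDSS}, Ma \cite{Ma} constructed aspherical $4$-manifolds whose fundamental groups are hyperbolic, have the same boundary, and lie in infinitely many quasi-isometry classes. They are told apart by conformal dimension, which does not determine the class of any one of them. In this paper we determine all quasi-isometries between the members of a large family of Gromov--Thurston $4$-manifolds.

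Let $T\subset\HH^3$ be the regular truncated tetrahedron whose four hexagonal faces meet one another at angle $\pi/15$. Its four triangular faces are orthogonal to the adjacent hexagons. The reflections in all eight faces generate a tiling of $\HH^3$, and the triangles of this tiling fit together into a family $\mathcal V$ of disjoint planes.

\begin{defn}
A triple $(N,F,V)$ is \emph{admissible} if:
\begin{itemize}
\item $N$ is a closed connected oriented hyperbolic $4$-manifold, and $F\subset N$ is a closed connected orientable embedded totally geodesic hypersurface;
\item $V\subset F$ is a totally geodesic surface, possibly disconnected, that divides $F$ into two parts $F^+$ and $F^-$, each with boundary $V$;
\item the universal cover of $F$, together with the preimage of $V$, is isometric to $(\HH^3,\bigcup\mathcal V)$.
\end{itemize}
The \emph{width} of the triple is the least distance between two distinct lifts of $F$ to $\HH^4$.
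\end{defn}

Cutting $N$ along $F^+$ and gluing $k$ copies cyclically gives the Gromov--Thurston manifold $M_k=M_k(N,F,V)$. Let $X_k(N,F,V)$ be its universal cover, with the cone metric pulled back from $N$. Our main technical result is the following.

\begin{thm}\label{thm:tech}
There are admissible triples of arbitrarily large width. Moreover, there are constants $k_0,w_0$ such that, if $(N,F,V)$ and $(N',F',V')$ are admissible of width at least $w_0$ and $k,k'\ge k_0$, then every quasi-isometry
\[
X_k(N,F,V)\longrightarrow X_{k'}(N',F',V')
\]
is at bounded distance from a unique isometry.
\end{thm}

Smoothing the cone metric gives the theorem that motivates the paper.

\begin{thm}\label{thm:main}
Let $M=M_k(N,F,V)$ and $M'=M_{k'}(N',F',V')$ be as in Theorem~\ref{thm:tech}, with the negatively curved Riemannian metrics of Subsection~\ref{sub:metric}.
\begin{itemize}
\item \textup{(Rigid manifolds)} $M$ is quasi-isometrically rigid, and $\pi_1(M)$ has finite index in its quasi-isometry group.
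\item \textup{(Rigid groups)} Every finitely generated group quasi-isometric to $\pi_1(M)$ is, modulo a finite normal subgroup, commensurable with $\pi_1(M)$.
\item \textup{(Classification)} The following are equivalent:
\begin{enumerate}
\item $\pi_1(M)$ and $\pi_1(M')$ are quasi-isometric;
\item $M$ and $M'$ have a common finite Riemannian cover;
\item $k=k'$, and the pairs $(N,V)$ and $(N',V')$ have a common finite cover.
\end{enumerate}
\end{itemize}
\end{thm}

All these manifolds have universal cover diffeomorphic to $\mathbb R^4$ and boundary at infinity $\Sph^3$. For this boundary, Theorem~\ref{thm:main} replaces the infinitely many classes of \cite{Ma} by Riemannian examples with a complete classification. It also allows us to count the classes.

\begin{thm}\label{thm:count}
Let $q(v)$ be the number of quasi-isometry classes of fundamental groups of closed Riemannian $4$-manifolds with sectional curvature in $[-1,0)$ and volume at most $v$. There are $a,b>0$ such that
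\[
v^{av}\le q(v)\le v^{bv}\qquad\text{for all large }v.
\]
\end{thm}

The upper bound follows from the count of homotopy types by Bader, Gelander and Sauer \cite{BGS}. The lower bound is new. The closed hyperbolic manifolds counted in \cite{BGLM,GL} lie in a single quasi-isometry class in each dimension.

Our results concern admissible triples and large degrees. We do not prove rigidity for all Gromov--Thurston manifolds, nor in dimension at least $5$; see Remark~\ref{rem:higher}.

\smallskip
\textbf{Outline of the proofs.} The components of the preimage of $F$ in $X=X_k(N,F,V)$ are branched hypersurfaces, which we call walls. They cut $X$ into chambers, which are convex subsets of $\HH^4$. The difficulty is to prove that quasi-isometries preserve the walls, since the topology of $\partial X=\Sph^3$ does not distinguish them. We find one exponent $p>3$ with two properties:
\begin{itemize}
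\item the first $\ell^p$-cohomology of a wall vanishes when $k$ is large;
\item when the width is large, functions of finite $p$-energy on $X$ separate any two boundary points that do not lie on a common wall.
\end{itemize}
The second property needs $p>3$, whereas a single copy of $\HH^3$ has nonzero cohomology for every $p>2$. So the branching has to raise the critical exponent of a wall by more than $1$. This is what the tile $T$ achieves: thirty copies of it surround each short edge, which is just enough for a local averaging argument. The angle $\pi/15$ also has the arithmetic property needed to embed the tiling in a closed $4$-manifold. Once the walls are preserved, so are the chambers, and these are rigid by \cite{BKM}.

Detecting a splitting by $\ell^p$-cohomology is an idea of Bourdon \cite{Bo} and Bourdon--Kleiner \cite{BK}, and we use a theorem of \cite{BK} for the second property. The averaging argument is in the spirit of Garland \cite{Ga} and \.Zuk \cite{Zu}. Assembling an isometry from rigid pieces is as in \cite{La}. The embedding uses the method of cutting and reflecting arithmetic manifolds, as in \cite{Ag,KRS}; see \cite{BY} for the arithmetic of Coxeter prisms. The main new ingredient is the vanishing theorem for walls, Proposition~\ref{prop:wall}.

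\smallskip
\textbf{Outline of the paper.} Section~\ref{sec:GT} describes the geometry of $X$. Section~\ref{sec:embed} constructs admissible triples. Section~\ref{sec:block} proves an energy estimate in one piece of a wall, and Section~\ref{sec:coh} establishes the two properties above. Theorem~\ref{thm:tech} is proved in Section~\ref{sec:tech}, and Theorems~\ref{thm:main} and~\ref{thm:count} in Section~\ref{sec:main}. For standard facts on hyperbolic spaces, boundaries and quasi-isometries we refer to \cite{BH,Gr}.

\smallskip
\textbf{Notations.}
\begin{itemize}
\item $\partial E$ is the boundary at infinity of a convex set $E$.
\item $\Sigma$, $B$, $Z$, $Y$ and $H$ denote a singular plane, a block, a wall, a chamber and a side of a chamber, as defined in Section~\ref{sec:GT}.
\item $C$ denotes a constant that may change from line to line.
\end{itemize}

\section{Gromov--Thurston manifolds}\label{sec:GT}

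Fix an admissible triple of width $w$ and a degree $k\ge2$, and write $X=X_k(N,F,V)$. The cone metric is locally $\mathrm{CAT}(-1)$, so $X$ is a proper $\mathrm{CAT}(-1)$ space; see \cite{Gr} and \cite[Section~2]{SV}. The map $M_k\to N$ lifts to a branched covering $\rho\colon X\to\HH^4$. If $\widetilde V\subset\HH^4$ is the preimage of $V$, then $X$ is the completion of the cover of $\HH^4\setminus\widetilde V$ given by the normal closure of the $k$th powers of the meridians. In particular $X$ depends only on $\widetilde V$ and $k$.

\subsection{Walls and chambers}

A \emph{singular plane} is a component of the preimage of $V$ in $X$, and a \emph{wall} is a component of the preimage of $F$. The singular planes cut each wall into pieces whose closures are called \emph{blocks}. The walls cut $X$ into pieces whose closures are called \emph{chambers}.

\begin{lemma}\label{lem:structure}
\leavevmode
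\begin{enumerate}
\item Walls and blocks are convex. Each block is isometric to the closure of a component of $\HH^3\setminus\bigcup\mathcal V$. Each singular plane lies in $2k$ blocks, and the incidence graph of the blocks and singular planes of a wall is a tree.
\item Each chamber $Y$ is convex, and its stabilizer in $\pi_1(M_k)$ acts cocompactly on it. It is isometric to a convex subset of $\HH^4$ bounded by infinitely many hyperplanes, its \emph{sides}, at mutual distances at least $w$.
\item Each side is a union of blocks. Distinct sides of a chamber lie in distinct walls, and distinct walls have disjoint boundaries at infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a singular plane the metric is
\begin{equation}\label{eq:cone}
dr^2+k^2\sinh^2r\,d\vartheta^2+\cosh^2r\,g_{\HH^2},\qquad \vartheta\in\mathbb R/2\pi\mathbb Z .
\end{equation}
In this model the wall consists of $2k$ half-hyperplanes, consecutive ones making an angle $\pi$, and the chambers are the sectors between them. A geodesic joining two of these half-hyperplanes passes through $r=0$ and stays in their union. So walls and blocks are locally convex, hence convex and simply connected. This gives (1).

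Cutting $N$ along $F$ produces one or two compact hyperbolic manifolds with totally geodesic boundary. Their lifts to $M_k$ are locally isometric embeddings. By \cite[II.4.14]{BH} their universal covers embed isometrically in $X$, and the images are the chambers. This gives (2).

Each side covers $F$, so it is a union of blocks. A geodesic between two distinct sides of $Y$ passes through $\Int Y$, so by convexity no wall contains both. A geodesic between distinct walls crosses some chamber from one side to another, so the walls are at distance at least $w$. Asymptotic rays in a $\mathrm{CAT}(-1)$ space are at distance zero, and (3) follows.
\end{proof}

Let $Y$ be a chamber and $o\in\Int Y$. Realize $Y$ in the ball model of $\HH^4$ with center $o$. Each side $H$ cuts off a closed round cap $D_H\subset\Sph^3$, smaller than a hemisphere. The caps are disjoint, and
\[
\Lambda=\Sph^3\setminus\bigcup_H\Int D_H
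\]
is the limit set of the stabilizer of $Y$. This group is convex cocompact of infinite covolume, so $\Lambda$ has measure zero by Ahlfors' theorem. Define the continuous map
\[
\theta\colon (X\cup\partial X)\setminus\{o\}\longrightarrow\Sph^3
\]
by sending $x$ to the initial direction of the geodesic from $o$ to $x$.

\begin{lemma}\label{lem:theta}
\leavevmode
\begin{enumerate}
\item We have $\theta^{-1}(\Lambda)=\{x\in\partial X:\theta(x)\in\Lambda\}\cup E_0$ for a subset $E_0$ of $\Int Y$. The first of these two sets is $\partial Y$, and $\theta$ identifies it with $\Lambda$.
\item If $E\subset X\setminus\Int Y$ is connected, then $\theta(E)\subset\Int D_H$ for a single side $H$. In particular $E$ meets at most one side.
\end{enumerate}
\end{lemma}

\begin{proof}
A geodesic from $o$ leaves $\Int Y$ only by meeting a side $H$, and then its direction lies in $\Int D_H$. A geodesic with direction in $\Lambda$ therefore stays in $\Int Y$, where it is determined by its direction. This gives (1). Since the open caps are disjoint, it also gives (2).
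\end{proof}

\begin{lemma}\label{lem:agree}
Let $E$ be a singular plane, a block or a chamber. Two isometric embeddings of $E$ in a $\mathrm{CAT}(-1)$ space that agree on $\partial E$ are equal.
\end{lemma}

\begin{proof}
Let $\ell\subset E$ be a line. The two embeddings send $\ell$ to the same oriented line. They also agree at the foot of the perpendicular to $\ell$ from a third point of $\partial E$, so they agree on $\ell$. The set on which they agree is closed and convex, and $E$ is the closed convex hull of the lines it contains.
\end{proof}

We will use two theorems about subsets of spheres. A \emph{Schottky set} is the complement in $\Sph^n$ of at least three disjoint round open balls. The boundaries of these balls are its \emph{peripheral spheres}.

\begin{thm}[{Bonk--Kleiner--Merenkov \cite[Theorem~1.1 and Section~2]{BKM}}]\label{thm:BKM}
Let $\Lambda\subset\Sph^n$ be a Schottky set, $n\ge2$. Then $\Lambda$ is connected, and it stays connected when one peripheral sphere is removed. If $\Lambda$ has measure zero, then every quasisymmetric map from $\Lambda$ onto a Schottky set in $\Sph^n$ is the restriction of a M\"obius transformation.
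\end{thm}

\begin{thm}[{Bourdon--Kleiner \cite[Theorem~1.2]{BK}}]\label{thm:BK}
For every $\alpha\in(0,1)$ there is $\Delta_\alpha\ge1$ with the following property. Let $\mathcal D$ be a countable family of closed subsets of positive diameter in a bounded metric space. Suppose that distinct members satisfy
\[
\operatorname{dist}(D_1,D_2)\ge\Delta_\alpha\min(\operatorname{diam}D_1,\operatorname{diam}D_2).
\]
If $z_1\ne z_2$ do not lie in a common member of $\mathcal D$, then there is an $\alpha$-H\"older function $u$, constant on each member of $\mathcal D$, with $u(z_1)\ne u(z_2)$.
\end{thm}

\subsection{The Riemannian metric}\label{sub:metric}

We recall the smoothing of \cite{GT}. Assume $w\ge1$. Fix $\varepsilon>0$ smaller than $1/4$ and smaller than a quarter of the least distance between planes of $\mathcal V$. Then the $\varepsilon$-neighborhoods of the singular planes are disjoint and have the form \eqref{eq:cone}.

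For each $k$ fix a smooth function $\sigma_k$ on $[0,\varepsilon]$ that equals $\sinh r$ near $0$, equals $k\sinh r$ near $\varepsilon$, and has $\sigma_k''>0$ for $r>0$. It exists because the tangent line to $k\sinh r$ at any $r>0$ passes below the origin. Replace $k\sinh r$ by $\sigma_k(r)$ in \eqref{eq:cone}. The resulting Riemannian metric has diagonal curvature operator, and the coordinate planes have curvatures $-1$, $-\sigma_k''/\sigma_k$ and $-\sigma_k'\tanh r/\sigma_k$. So its curvature lies between two negative constants that depend only on $k$.

An isometry between two of our cone metrics preserves the singular planes, the cone angle and the coordinate $r$, and it changes $\vartheta$ by a rotation or a reflection. Hence it is also an isometry of the Riemannian metrics. In particular the Riemannian metric descends to $M_k$.

\section{Embedding the tiling in hyperbolic $4$-manifolds}\label{sec:embed}

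A subset of a group is \emph{separable} if it is closed in the profinite topology. We use the following facts.
\begin{itemize}
\item[(S1)] In a cocompact arithmetic lattice of simplest type in $\Isom(\HH^n)$, quasiconvex subgroups are separable \cite{BHW}. In a hyperbolic group with this property, every product of finitely many quasiconvex subgroups is separable \cite{Mi}.
\item[(S2)] In a finitely generated group of real matrices, the stabilizer of a vector $e$ is separable. Indeed, the matrix entries and the coordinates of $e$ generate a finitely generated ring. If $ge\ne e$, then $ge\neq e$ in some finite quotient of that ring.
\end{itemize}

\begin{prop}\label{prop:exist}
For every $w>0$ there is an admissible triple of width at least $w$.
\end{prop}

\begin{proof}
\textbf{An arithmetic lattice.} Let $c=2\cos(\pi/15)$, and let $\mathcal O$ be the ring of integers of $\mathbb Q(c)$. On the free $\mathcal O$-module with basis $e_0,\dots,e_4$ define a symmetric bilinear form by
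\[
\langle e_0,e_0\rangle=1,\quad \langle e_0,e_i\rangle=0,\quad \langle e_i,e_i\rangle=2,\quad \langle e_i,e_j\rangle=-c
\qquad(1\le i\ne j\le4).
\]
Its Gram matrix has eigenvalues $1$, $2-3c$, and $2+c$ three times. So it has signature $(4,1)$. The other conjugates of $c$ are $2\cos(j\pi/15)$ for $j=7,11,13$. They lie in $(-2,2/3)$, so the conjugate forms are positive definite. Hence the automorphisms of the module that preserve the form and $\HH^4$ make up a cocompact arithmetic lattice $\Gamma_0$ of simplest type.

Let $\Pi=e_0^\perp\cong\HH^3$. The planes $e_1^\perp,\dots,e_4^\perp$ in $\Pi$ meet at angle $\pi/15$, so they carry the hexagonal faces of a copy of $T$. Let $W<\Gamma_0$ be generated by the reflections $x\mapsto x-\langle x,e_i\rangle e_i$ for $1\le i\le4$ and by the permutations of $e_1,\dots,e_4$. Then $B=WT$ is the closure of a component of $\Pi\setminus\bigcup\mathcal V$. The group $W$ acts cocompactly on the convex set $B$, so it is quasiconvex, and it is transitive on the planes bounding $B$.

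Let $Q\subset\HH^4$ be the hyperplane with normal vector $c(e_1+e_2+e_3)+(2-2c)e_4$. This vector is orthogonal to $e_0,\dots,e_3$, so $Q$ meets $\Pi$ orthogonally along one of the planes bounding $B$. Hence any two $W$-translates of $Q$ are equal or disjoint. The normal vector is integral. So the $\Gamma_0$-orbit of $Q$ is locally finite, and the stabilizer $S$ of $Q$ in $\Gamma_0$ acts cocompactly on $Q$.

\textbf{Removing intersections.} Consider the sets
\[
E_1=\{g\in\Gamma_0\setminus S: gQ\cap Q\ne\emptyset\},\qquad
E_2=\{g\in\Gamma_0\setminus WS: gQ\cap B\ne\emptyset\}.
\]
By cocompactness and local finiteness, $E_1$ is a finite union of double cosets $SgS$, and $E_2$ is a finite union of double cosets $WgS$. Moreover $E_1$ is disjoint from $SWS$. By (S1) there is a normal subgroup $\Gamma_1$ of finite index in $\Gamma_0$ such that
\[
E_1\cap SWS\,\Gamma_1=\emptyset,\qquad E_2\cap WS\,\Gamma_1=\emptyset .
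\]
Put $\Gamma_2=W\Gamma_1$. The $\Gamma_2$-translates of $Q$ are pairwise equal or disjoint, and those that meet $B$ are the $W$-translates.

\textbf{Reflecting.} These hyperplanes cut $\HH^4$ into convex regions. Let $U$ be the closed region that contains $B$. Its stabilizer in $\Gamma_2$ contains $W$ and acts cocompactly on $U$. This stabilizer and the reflections in the hyperplanes bounding $U$ generate a cocompact lattice $\Gamma^*$. It preserves a tiling of $\HH^4$ by copies of $U$. The dual graph of this tiling is a tree, so we can color the tiles alternately black and white.

The subgroup of $\Gamma^*$ generated by $W$ and the reflection in $Q$ fixes $e_0$ and acts cocompactly on $\Pi$. The translates of $B$ under this subgroup fill $\Pi$. Therefore the tiling by copies of $U$ cuts $\Pi$ exactly along the planes of $\mathcal V$, and the two sides of each such plane have different colors.

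Let $S_0$ be the stabilizer of $e_0$ in $\Gamma^*$. The elements $g\in\Gamma^*\setminus S_0$ with $d(g\Pi,\Pi)\le w$ form finitely many double cosets of $S_0$. By (S2), some normal subgroup $\Gamma$ of finite index contains none of them. Passing to a further subgroup, we may assume that $\Gamma$ is torsion-free and preserves orientation and colors.

Let $N=\HH^4/\Gamma$. The image $F$ of $\Pi$ is closed, embedded and two-sided, and its lifts are at distance more than $w$ from one another. The image $V$ of $\bigcup\mathcal V$ divides $F$ into a black part and a white part. So $(N,F,V)$ is admissible.
\end{proof}

\section{An energy estimate in a block}\label{sec:block}

Each wall $Z$ is tiled by copies of $T$, by pulling back the tiling of the hyperplane $\rho(Z)$. The $1$-skeleton of this tiling is a connected graph of bounded valence, quasi-isometric to $Z$. Its edges are of two kinds. A \emph{plane edge} is an edge of a triangle and lies in a singular plane. A \emph{bridge} is an edge where two hexagonal faces of a tile meet.

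Fix a block $B$. The following properties are immediate from the shape of $T$.
\begin{itemize}
\item[(B1)] Each singular plane is triangulated with $30$ triangles at every vertex.
\item[(B2)] Each vertex $v$ of $B$ lies on exactly one bridge of $B$. We call its other end $\bar v$. A bridge is the common perpendicular of two singular planes, so two planes are joined by at most one bridge.
\item[(B3)] The edges of a hexagon are alternately bridges and plane edges, and its three plane edges lie in three distinct planes. Each plane edge of $B$ lies in exactly one hexagon of $B$.
\item[(B4)] A bridge $[v,\bar v]$ lies in $30$ hexagons. They correspond bijectively to the plane edges at $v$, and also to the plane edges at $\bar v$.
\end{itemize}

\subsection{The triangulation of a singular plane}

Let $A$ be the adjacency operator of the triangulation in (B1). Thus $Ag(x)$ is the sum of $g$ over the $30$ neighbors of $x$.

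\begin{lemma}\label{lem:norm}
There is $p>3$ such that the norm of $A$ on $\ell^p$ is less than $29/2$.
\end{lemma}

\begin{proof}
The norm on $\ell^\infty$ is $30$. By Riesz--Thorin interpolation, it suffices to prove that the norm on $\ell^3$ is less than $29/2$.

Choose a root vertex. The combinatorial spheres about it are cycles. Call a neighbor of $x$ a \emph{parent}, a \emph{sibling} or a \emph{child} according as it is closer to the root than $x$, equally far, or farther. Every vertex other than the root has two siblings and one or two parents. Its first and last child have two parents, and its other children have one. So a vertex with one parent has $25+2$ children, and a vertex with two parents has $24+2$. The $30$ children of the root have one parent.

For adjacent vertices $x,y$ define
\[
t(x,y)=
\begin{cases}
3&\text{if $y$ is the only parent of $x$},\\
5/3&\text{if $y$ is one of two parents of $x$},\\
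1&\text{if $y$ is a sibling of $x$},\\
1/2&\text{if $y$ is a child of $x$ and has two parents},\\
1/3&\text{if $y$ is a child of $x$ and has one parent}.
\end{cases}
\]
The sums over the neighbors of a vertex $z$ are as follows:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c}
z&\sum_y t(z,y)&\sum_x t(x,z)^{-2}\\ \hline
\text{root}&10&\frac{30}{9}\\
\text{one parent}&3+2+1+\frac{25}3=\frac{43}3&9+2+\frac{18}{25}+\frac{25}9=\frac{3262}{225}\\
\text{two parents}&\frac{10}3+2+1+\frac{24}3=\frac{43}3&8+2+\frac{18}{25}+\frac{24}9=\frac{3012}{225}
\end{array}
\]
By H\"older's inequality,
\[
|Ag(x)|^3\le\Big(\sum_y t(x,y)\Big)^2\sum_y t(x,y)^{-2}|g(y)|^3 .
\]
Summing over $x$ gives $\|Ag\|_3^3\le(\frac{43}3)^2\,\frac{3262}{225}\,\|g\|_3^3$. Both $\frac{43}3$ and $\frac{3262}{225}$ are less than $\frac{29}2$.
\end{proof}

We fix this exponent $p$ for the rest of the paper. The \emph{energy} of a function $f$ on the vertices of a graph is the sum of $|f(x)-f(y)|^p$ over its edges. We write $\E_\Sigma(f)$ for the part of the energy that comes from the plane edges in $\Sigma$.

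\subsection{One plane is controlled by the others}

\begin{lemma}\label{lem:block}
There is an absolute constant $C_0$ with the following property. Let $f$ be a function of finite energy on the vertices of a block $B$, and let $\Sigma_0$ be one of the singular planes of $B$. Put
\[
\E'=\sum_{\Sigma\subset B,\ \Sigma\ne\Sigma_0}\E_\Sigma(f).
\]
\begin{enumerate}
\item The sum of $|f(\bar v)-f(v)|^p$ over the bridges of $B$ that miss $\Sigma_0$ is at most $C_0\E'$.
\item The function $\bar f(v)=f(\bar v)$ satisfies $\E_{\Sigma_0}(\bar f)\le C_0\E'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $g(v)=|f(\bar v)-f(v)|$ if the bridge $[v,\bar v]$ misses $\Sigma_0$, and $g(v)=0$ otherwise. Then $g(v)=g(\bar v)$, and $g\in\ell^p$ because $f$ has finite energy. We let $A$ act separately on each singular plane of $B$.

Suppose that $[v,\bar v]$ misses $\Sigma_0$. A hexagon containing it has consecutive vertices
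\begin{equation}\label{eq:hex}
v,\ x,\ \bar x,\ \bar y,\ y,\ \bar v,
\end{equation}
where $[v,x]$, $[\bar x,\bar y]$ and $[y,\bar v]$ are plane edges. This hexagon meets $\Sigma_0$ only if $[x,\bar x]$ joins the plane of $v$ to $\Sigma_0$. By (B2), that happens for at most one of the $30$ hexagons. For each of the others, the triangle inequality gives
\[
g(v)\le g(x)+g(y)+|f(v)-f(x)|+|f(\bar x)-f(\bar y)|+|f(y)-f(\bar v)| .
\]
Add these inequalities for $29$ hexagons that miss $\Sigma_0$. By (B4),
\begin{equation}\label{eq:garland}
29\,g(v)\le Ag(v)+Ag(\bar v)+e(v),
\end{equation}
where $e(v)$ is a sum of $87$ absolute differences of $f$ across plane edges outside $\Sigma_0$. At the remaining vertices \eqref{eq:garland} holds with $e(v)=0$. By (B3) each plane edge occurs in $e(v)$ for at most six vertices $v$, so $\|e\|_p^p\le6\cdot87^{p-1}\E'$. Taking norms in \eqref{eq:garland} gives
\[
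(29-2\|A\|)\,\|g\|_p\le\|e\|_p .
\]
Lemma~\ref{lem:norm} now gives (1).

For (2), let $[v,x]$ be a plane edge in $\Sigma_0$, and label its hexagon as in \eqref{eq:hex}. The bridge $[y,\bar y]$ misses $\Sigma_0$, so
\[
|\bar f(x)-\bar f(v)|\le|f(\bar x)-f(\bar y)|+g(y)+|f(y)-f(\bar v)| .
\]
Distinct edges of $\Sigma_0$ give distinct hexagons. Each plane edge, and each bridge that misses $\Sigma_0$, lies in at most one hexagon that meets $\Sigma_0$. So we may take $p$th powers, sum over the edges of $\Sigma_0$, and apply (1).
\end{proof}

\section{The $\ell^p$-cohomology of walls and chambers}\label{sec:coh}

We can now fix the constants of Theorem~\ref{thm:tech}. Choose $k_0\ge2$ with $2k_0-1\ge C_0$. Choose $\alpha\in(3/p,1)$, which is possible because $p>3$, and define $w_0>1$ by
\[
\cosh w_0=1+\pi^2\Delta_\alpha(1+\Delta_\alpha).
\]

\subsection{Vanishing on walls}

\begin{prop}\label{prop:wall}
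Suppose $k\ge k_0$. Then every function of finite energy on the vertices of a wall is the sum of a constant and a function in $\ell^p$.
\end{prop}

\begin{proof}
Let $f$ have finite energy. We first modify $f$ by an $\ell^p$ function so that it is minimizing on every singular plane.

If $h$ is an $\ell^p$ function on the vertices of a singular plane $\Sigma$, then Lemma~\ref{lem:norm} gives
\begin{equation}\label{eq:poincare}
15\|h\|_p\le\|30h-Ah\|_p\le C\,\E_\Sigma(h)^{1/p}
\end{equation}
with an absolute constant $C$. So the differentials of such functions form a closed subspace of the reflexive space of $\ell^p$ functions on edges. Hence there is $h_\Sigma\in\ell^p$ that minimizes $\E_\Sigma(f+h_\Sigma)$. Comparison with $h=0$ gives $\E_\Sigma(h_\Sigma)\le2^p\E_\Sigma(f)$. By \eqref{eq:poincare}, the sum $\sum_\Sigma\|h_\Sigma\|_p^p$ is finite.

Every vertex lies in exactly one singular plane, so the $h_\Sigma$ combine to give an $\ell^p$ function on the wall. Adding it to $f$ keeps the energy finite. We may therefore assume that
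\begin{equation}\label{eq:min}
\E_\Sigma(f)\le\E_\Sigma(f+h)\qquad\text{for all $\Sigma$ and all $h\in\ell^p$},
\end{equation}
and we must show that $f$ is constant.

Let $B$ be a block and $\Sigma_0\subset B$ a singular plane. The function $\bar f-f$ on $\Sigma_0$ consists of differences of $f$ across distinct bridges, so it lies in $\ell^p$. By \eqref{eq:min} and Lemma~\ref{lem:block}(2),
\begin{equation}\label{eq:grow}
\E_{\Sigma_0}(f)\le C_0\sum_{\Sigma\subset B,\ \Sigma\ne\Sigma_0}\E_\Sigma(f).
\end{equation}

Root the tree of Lemma~\ref{lem:structure}(1) at a singular plane $\Sigma_*$. Say that a plane has \emph{depth} $j$ if the path to it from $\Sigma_*$ passes through $j$ blocks. Let $s_j$ be the sum of $\E_\Sigma(f)$ over the planes of depth $j$. A plane of depth $j$ lies in at least $2k-1$ blocks whose other planes all have depth $j+1$. Each plane of depth $j+1$ lies in exactly one such block. Summing \eqref{eq:grow} over these blocks gives
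\[
(2k-1)s_j\le C_0\,s_{j+1}.
\]
So the sequence $s_j$ is nondecreasing. It is also summable, and hence $\E_{\Sigma_*}(f)=s_0=0$.

Since $\Sigma_*$ was arbitrary, $f$ is constant on every singular plane. Every bridge misses some plane of its block, so Lemma~\ref{lem:block}(1) shows that $f$ takes equal values at its two ends. Thus $f$ is constant.
\end{proof}

\subsection{Functions that vary in one chamber}

\begin{prop}\label{prop:chamber}
Suppose $w\ge w_0$. Let $\xi\ne\eta$ be points of $\partial X$ that do not lie in the boundary of a common wall. Then there is a bounded function $f$ on $X\cup\partial X$ such that:
\begin{enumerate}
\item $f$ is continuous at every point of $\partial X$, and $f(\xi)\ne f(\eta)$;
\item if $R>0$ and $(x_i)$ is a family of points of $X$ with boundedly many indices in each unit ball, then
\[
\sum_i\osc_R(f,x_i)^p<\infty,
\]
where $\osc_R(f,x)$ is the oscillation of $f$ on the closed ball of radius $R$ about $x$.
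\end{enumerate}
\end{prop}

\begin{proof}
The geodesic from $\xi$ to $\eta$ lies in no wall, so it contains an interior point $o$ of a chamber $Y$. We use the caps $D_H$ and the map $\theta$ of Section~\ref{sec:GT}. The points $\theta(\xi)$ and $\theta(\eta)$ are antipodal, so no cap contains both.

Consider two caps with angular radii $r_1\le r_2$ and at angular distance $s=2r_1\Delta$ from each other. The distance $d$ between the corresponding sides satisfies
\[
\cosh d=1+\frac{\cos(r_1+r_2)-\cos(r_1+r_2+s)}{\sin r_1\sin r_2}
\le1+\frac{\pi^2}{4}\cdot\frac{s(r_1+r_2+s)}{r_1r_2}.
\]
The right side is at most $1+\pi^2\Delta(1+\Delta)$. Since $d\ge w_0$, we get $\Delta\ge\Delta_\alpha$. By Theorem~\ref{thm:BK} there is an $\alpha$-H\"older function $u$ on $\Sph^3$ that is constant on each cap and separates $\theta(\xi)$ from $\theta(\eta)$. Put $f=u\circ\theta$ away from $o$, and $f(o)=0$. Then (1) holds.

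If the $R$-ball about $x$ misses $\Int Y$, then $\osc_R(f,x)=0$ by Lemma~\ref{lem:theta}(2). In general, comparison of angles at $o$ with $\HH^2$ gives
\[
\osc_R(f,x)\le Ce^{-\alpha\,d(o,x)}.
\]
Since $Y$ is isometric to a subset of $\HH^4$, there are at most $Ce^{3j}$ indices $i$ with $d(x_i,Y)\le R$ and $d(o,x_i)\le j$. So the sum in (2) is at most $C\sum_je^{(3-\alpha p)j}$, which is finite.
\end{proof}

\section{Proof of Theorem \ref{thm:tech}}\label{sec:tech}

The first assertion is Proposition~\ref{prop:exist}. For the second, let $\phi\colon X\to X'$ be a quasi-isometry between two spaces as in the theorem, and let $\partial\phi$ be its boundary homeomorphism.

\subsection{Walls are preserved}

\begin{lemma}\label{lem:walls}
There is a bijection $Z\mapsto Z'$ from the walls of $X$ to the walls of $X'$ such that $\partial\phi(\partial Z)=\partial Z'$.
\end{lemma}

\begin{proof}
Let $Z$ be a wall of $X$, and let $\xi\ne\eta$ be points of $\partial Z$. Suppose that their images do not lie in the boundary of a common wall. Take a function $f$ on $X'\cup\partial X'$ that separates the images, as in Proposition~\ref{prop:chamber}.

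The images under $\phi$ of the vertices of $Z$ form a family with boundedly many indices in each unit ball. Adjacent vertices have images at bounded distance. So $f\circ\phi$ has finite energy on the vertices of $Z$. By Proposition~\ref{prop:wall}, it tends to a single constant at infinity. But it tends to different values along sequences of vertices converging to $\xi$ and to $\eta$. This is a contradiction.

Distinct walls have disjoint boundaries, so $\partial\phi(\partial Z)\subset\partial Z'$ for a single wall $Z'$. The same argument for a quasi-inverse of $\phi$ gives equality and bijectivity.
\end{proof}

\subsection{Chambers are preserved}

Call two distinct walls \emph{adjacent} if they meet a common chamber. Let $\mathcal W(Y)$ be the set of walls that meet a chamber $Y$, that is, the walls containing its sides.

\begin{lemma}\label{lem:adjacent}
\leavevmode
\begin{enumerate}
\item Distinct walls $Z_1,Z_2$ are adjacent if and only if, for every third wall $Z_3$, some connected subset of $\partial X\setminus\partial Z_3$ meets both $\partial Z_1$ and $\partial Z_2$.
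\item If $Z_1,Z_2\in\mathcal W(Y)$ are distinct, then a third wall belongs to $\mathcal W(Y)$ if and only if it is adjacent to both of them.
\item $\partial Y$ is the set of limits of sequences $\xi_j\in\partial Z_j$, where the $Z_j$ are distinct members of $\mathcal W(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $Z_1$ and $Z_2$ meet $Y$. By Lemma~\ref{lem:theta}(2), the set $\theta(\partial Z_3)$ lies in one closed cap $D_H$. So $\partial Y\cap\partial Z_3\subset\partial H$. This intersection is $\partial H$ if $H\subset Z_3$, and otherwise it is empty by Lemma~\ref{lem:structure}(3). By Theorem~\ref{thm:BKM} the set $\partial Y\setminus\partial Z_3$ is connected, and it meets both $\partial Z_1$ and $\partial Z_2$.

Conversely, suppose that $Z_1$ and $Z_2$ are not adjacent, and follow a geodesic from $Z_1$ to $Z_2$. On leaving $Z_1$ it crosses the interior of a chamber $Y$, from a side $H_1\subset Z_1$ to another side $H$. The wall $Z_3$ containing $H$ differs from $Z_1$ and $Z_2$. The rest of the geodesic, together with $Z_2$, is connected, meets $H$, and misses $\Int Y$. So Lemma~\ref{lem:theta}(2) gives
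\[
\theta(\partial Z_1)\subset D_{H_1},\qquad\theta(\partial Z_2)\subset D_H .
\]
If a connected subset of $\partial X$ meets $\partial Z_1$ and $\partial Z_2$, then its image under $\theta$ meets the round sphere bounding $D_H$. By Lemma~\ref{lem:theta}(1), the subset itself meets $\partial H\subset\partial Z_3$.

(2) Members of $\mathcal W(Y)$ are adjacent by definition. Suppose that $Z\notin\mathcal W(Y)$, and that for $i=1,2$ a chamber $Y_i$ meets both $Z$ and $Z_i$. Then $Y_i\ne Y$. So the connected set $Z_1\cup Y_1\cup Z\cup Y_2\cup Z_2$ misses $\Int Y$ and meets two sides of $Y$. This contradicts Lemma~\ref{lem:theta}(2).

(3) For such a sequence the points $\theta(\xi_j)$ lie in distinct caps, so their limit lies in no open cap. By Lemma~\ref{lem:theta}(1), the limit of $\xi_j$ lies in $\partial Y$. The set of all such limits is closed, nonempty, and invariant under the stabilizer of $Y$. That group acts minimally on its limit set $\partial Y$, so the set of limits is all of $\partial Y$.
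\end{proof}

By Lemmas~\ref{lem:walls} and~\ref{lem:adjacent}(1), the bijection between walls preserves adjacency in both directions. By Lemma~\ref{lem:adjacent}(2), it carries each set $\mathcal W(Y)$ onto a set $\mathcal W(Y')$. By Lemma~\ref{lem:adjacent}(3),
\[
\partial\phi(\partial Y)=\partial Y'.
\]
A chamber is the convex hull of its boundary at infinity, so $Y'$ is unique. Using a quasi-inverse, we see that $Y\mapsto Y'$ is a bijection between the chambers of $X$ and those of $X'$.

\subsection{The isometry}

The map $\partial\phi$ is quasisymmetric for visual metrics. If the base point $o$ lies in $Y$, then the visual metric $e^{-(\xi|\eta)_o}$ restricts on $\partial Y$ to half the chordal metric of $\Sph^3$. So $\partial\phi$ restricts to a quasisymmetric map between the Schottky sets $\partial Y$ and $\partial Y'$. These have measure zero, so the restriction is M\"obius by Theorem~\ref{thm:BKM}. Hence there is an isometry $g_Y\colon Y\to Y'$ that agrees with $\partial\phi$ on $\partial Y$.

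Let $x$ belong to two distinct chambers $Y_1$ and $Y_2$. Their sides are unions of blocks. So both chambers contain the singular plane through $x$, if there is one, and otherwise both contain the unique block through $x$. By Lemma~\ref{lem:agree}, the maps $g_{Y_1}$ and $g_{Y_2}$ agree on this plane or block. Thus the $g_Y$ fit together to give a map $g\colon X\to X'$.

Every geodesic segment is a finite union of segments lying in chambers, so $g$ is $1$-Lipschitz. A quasi-inverse of $\phi$ gives in the same way a $1$-Lipschitz map, which is inverse to $g$ on each chamber. So $g$ is an isometry. By construction it maps chambers to chambers, and therefore walls to walls.

The boundary maps of $g$ and $\phi$ agree on $\bigcup_Y\partial Y$. This set is nonempty and $\pi_1(M_k)$-invariant, so it is dense in $\partial X$. Hence $g$ and $\phi$ have the same boundary map. By the Morse lemma they are at bounded distance, with a bound that depends only on the two spaces and on the quasi-isometry constants of $\phi$. Uniqueness follows from Lemma~\ref{lem:agree}. \qed

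\begin{remark}\label{rem:higher}
Proposition~\ref{prop:chamber} and the arguments of this section work in every dimension $n\ge4$, with $3$ replaced by $n-1$. What is missing for $n\ge5$ is a family of examples, of large width, whose walls satisfy Proposition~\ref{prop:wall} for a fixed $p>n-1$. We do not know whether one exists.
\end{remark}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:count}}\label{sec:main}

\begin{lemma}\label{lem:discrete}
Let $\mathcal A$ be a locally finite family of proper totally geodesic subspaces of $\HH^n$. Consider the points of $\partial\HH^n$ that are limits of sequences of distinct members. If they do not lie in a round hypersphere, then the group of isometries preserving $\mathcal A$ is discrete.
\end{lemma}

\begin{proof}
The group is closed, so it is a Lie group. Its identity component preserves each member of $\mathcal A$. It therefore fixes all the limit points, and so it is trivial.
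\end{proof}

\textbf{Proof of Theorem \ref{thm:main}.} Write $G=\pi_1(M)$. The cone metric and the Riemannian metric on $X$ are both $G$-invariant, so the identity is a quasi-isometry between them. Isometries of the cone metric preserve the Riemannian metric, by Subsection~\ref{sub:metric}. So Theorem~\ref{thm:tech} shows that $M$ is quasi-isometrically rigid, and that the quasi-isometry group of $G$ is $\Isom(X)$.

The group $\Isom(X)$ permutes the chambers. The stabilizer of a chamber $Y$ acts faithfully on $Y$, because a Riemannian isometry is determined by its restriction to an open set. It is discrete by Lemma~\ref{lem:discrete}, applied to the sides of $Y$. It therefore contains the cocompact stabilizer of $Y$ in $G$ with finite index. Since $G$ has finitely many orbits of chambers, $G$ has finite index in $\Isom(X)$.

A finitely generated group quasi-isometric to $G$ acts on $X$ by uniform quasi-isometries, up to bounded error, and this quasi-action is proper and cobounded. By Theorem~\ref{thm:tech} and the uniform bound at the end of its proof, the quasi-action is at bounded distance from an isometric action. The resulting homomorphism to $\Isom(X)$ has finite kernel and cocompact image. The image has finite index, so it is commensurable with $G$.

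It remains to prove the classification. Clearly (2) implies (1). Also (3) implies (1), because $X$ depends only on $\widetilde V$ and $k$. Now assume (1), and let $g\colon X\to X'$ be an isometry given by Theorem~\ref{thm:tech}. Comparing cone angles gives $k=k'$. The map $g$ is a Riemannian isometry, and $gGg^{-1}$ and $\pi_1(M')$ both have finite index in $\Isom(X')$. This proves (2).

The maps $\rho$ and $\rho'\circ g$ are local isometries from the connected nonsingular part of $X$ to $\HH^4$. So there is $\bar g\in\Isom(\HH^4)$ with
\begin{equation}\label{eq:descend}
\rho'\circ g=\bar g\circ\rho .
\end{equation}
Then $\bar g(\widetilde V)=\widetilde V'$. By Lemma~\ref{lem:discrete} the symmetry group of $\widetilde V'$ is discrete. It contains the cocompact lattices $\bar g\,\pi_1(N)\,\bar g^{-1}$ and $\pi_1(N')$, so they are commensurable. This proves (3). \qed

\smallskip
\textbf{Proof of Theorem \ref{thm:count}.} By \cite[Theorem~1.5]{BGS}, the manifolds in the statement have at most $v^{bv}$ homotopy types for large $v$. This is the upper bound. For the lower bound we count finite covers, as in \cite{BGLM}, and branch each of them along a single lift of $V$.

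Fix $k\ge k_0$ and an admissible triple $(N,F,V)$ of width at least $w_0$. Let $\Gamma=\pi_1(N)$, let $\Pi\subset\HH^4$ be a lift of $F$, and let $\Gamma_\Pi$ be its stabilizer.

We first arrange that $\Gamma$ has a free quotient, following \cite{Lu}. The group $\Gamma$ acts without inversions on the tree dual to the lifts of $F$. There are at most two orbits of vertices, and every vertex has infinite valence. Choose three edges at one vertex of each orbit. The edge stabilizers are separable by (S2). So there is a normal subgroup of finite index under which the three edges at each chosen vertex are pairwise inequivalent. Its quotient graph is finite and has all valences at least $3$, so the fundamental group of this graph is free of rank at least $2$. Replace $N$ by the corresponding cover, and $F$ by the image of $\Pi$. We then have an epimorphism $\chi$ from $\Gamma$ to the free group $\mathbb F_2$ with $\chi(\Gamma_\Pi)=1$.

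The group $\mathbb F_2$ has at least $d!$ subgroups $L$ of index $d$. For each of them put $\Gamma_L=\chi^{-1}(L)$ and $N_L=\HH^4/\Gamma_L$. Since $\Gamma_\Pi\subset\Gamma_L$, the image of $\Pi$ in $N_L$ is a copy $F_L$ of $F$, containing a copy $V_L$ of $V$. The triple $(N_L,F_L,V_L)$ is admissible of width at least $w_0$. Let $M_L$ be its $k$-fold branched cover. After rescaling by a constant that depends only on $k$, the curvature of $M_L$ lies in $[-1,0)$. Its volume is then at most $Cd$, where $C$ does not depend on $L$ or $d$.

The lifts of $F_L$ to $\HH^4$ form the family $\Gamma_L\Pi$. This family determines $L$, because $\Gamma_L=\{\gamma\in\Gamma:\gamma\Pi\in\Gamma_L\Pi\}$. Let $\Omega$ be the group of isometries of $\HH^4$ that preserve $\Pi$ and the family $\mathcal V$ in $\Pi$. It is discrete by Lemma~\ref{lem:discrete}, so it contains $\Gamma_\Pi$ with some finite index $J$.

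Suppose that $\pi_1(M_L)$ and $\pi_1(M_{L'})$ are quasi-isometric. The isometry given by Theorem~\ref{thm:tech} preserves walls and singular planes. So the isometry $\bar g$ in \eqref{eq:descend} carries $\Gamma_L\Pi$ to $\Gamma_{L'}\Pi$, and it carries the lifts of $V_L$ to those of $V_{L'}$. After composing with an element of $\Gamma_{L'}$, we may assume that $\bar g\in\Omega$. Since $\Gamma_\Pi$ preserves the family $\Gamma_L\Pi$, this family has at most $J$ images under $\Omega$. Hence at most $J$ subgroups $L'$ give the quasi-isometry class of $\pi_1(M_L)$.

We conclude that $q(Cd)\ge d!/J$ for every $d$. Taking $d=\lfloor v/C\rfloor$ gives the lower bound. \qed

\end{document}
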